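\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\D}{\mathbb D}
\newcommand{\PP}{\mathbb P}
\newcommand{\A}{\mathcal A}
\newcommand{\N}{\mathcal N}
\newcommand{\db}{\bar\partial}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title[Regularity of planar viscous drops]{Planar viscous drops with surface tension are regular as long as they are Lipschitz}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
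We study the free boundary Navier--Stokes equations with surface tension for a planar drop. We prove that a smooth solution, with data of any size, cannot break down while the fluid domain remains uniformly Lipschitz. Nothing is assumed about the velocity or the curvature, and the Lipschitz constant need not be small. The proof shows that inertia is negligible at the scale of any concentration of curvature. It then rules out the concentration by means of the holomorphic conservation laws of planar Stokes flow.
\end{abstract}

\maketitle

\section{Introduction}

In this paper we ask how a viscous free surface flow with large data can lose regularity. We first explain how the question depends on the surface energy, and then give the equations and review earlier work.

\subsection{Surface energies}
Remond-Tiedrez and Tice \cite{RT} consider a viscous fluid whose free surface carries an energy made of area and bending terms. They prove global existence and exponential decay near equilibrium. Like the global results of Beale \cite{Be} and Solonnikov \cite{So88} for surface tension, theirs is a small data theorem.

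For large data the first case to understand is dimension two, where the Navier--Stokes equations in a fixed domain are globally regular. A bending energy bounds the curvature in $L^2$, and the large data theory of a fluid under an elastic beam rests on this bound \cite{GH,SS,Liu}. Surface tension bounds only the length. At small scales the surface relaxes like $\partial_t\eta=-|\partial_x|\eta$, whose scaling leaves the slope invariant. The energy is therefore supercritical, and a Lipschitz bound is exactly critical. Such a bound leaves room for corners, and for oscillations with slope of order one at ever smaller scales. We show that neither can form.

\subsection{Fluid equations}
The fluid occupies a bounded simply connected domain $\Omega(t)\subset\R^2$. Its boundary $\Gamma(t)$ has outer normal $n$, curvature $\kappa$ and normal speed $V$. We choose units in which the density and the surface tension are $1$ and the viscosity is $1/2$. Put $D_t=\partial_t+u\cdot\nabla$, $\D u=\frac12(\nabla u+\nabla u^T)$ and $S(u,p)=\D u-pI$. The equations are
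\begin{equation}\label{NS}
\begin{cases}
D_tu=\dv S(u,p),\quad \dv u=0&\text{in }\Omega(t),\\
S(u,p)n=-\kappa n,\quad V=u\cdot n&\text{on }\Gamma(t).
\end{cases}
\end{equation}
Smooth solutions satisfy
\begin{equation}\label{energy}
\frac d{dt}\Big(\frac12\int_\Omega|u|^2+|\Gamma|\Big)+\int_\Omega|\D u|^2=0 .
\end{equation}

Local solvability is due to Solonnikov \cite{So92}. A solution may end in a splash, at which two regular parts of the boundary meet. This was proved in \cite{CCFGG,CS} without surface tension and by Giga--Gu \cite{GG} with it. The local theory continues a solution as long as subcritical norms of both the velocity and the surface stay bounded. We know of no earlier criterion for \eqref{NS} that uses only the critical size of the surface. For comparison, the slope criterion for the Muskat problem in \cite{CGSV} asks for a modulus of continuity of the slope.

Without inertia, Hopper \cite{Hop}, Richardson \cite{Ri} and Cummings--Howison--King \cite{CHK} found that moments of holomorphic functions evolve in a simple way, and this leads to many exact solutions. Jeong--Moffatt \cite{JM} found steady forced flows with extremely large curvature.

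\section{Main result}

\begin{definition}
A bounded domain $\Omega$ is \emph{$(M,\rho_0)$-Lipschitz} if every boundary point is the origin of Cartesian coordinates in which
\[
\Omega\cap B_{\rho_0}=\{y<\eta(x)\}\cap B_{\rho_0},\qquad \eta:\R\to\R,\quad |\eta'|\le M .
\]
\end{definition}

A \emph{smooth solution} consists of a smooth family of smooth domains and of functions $u,p$ that are smooth up to the boundary.

\begin{theorem}\label{main}
Let $(\Omega,u,p)$ be a smooth solution of \eqref{NS} on $[0,T)$, where $0<T\le\infty$. Suppose that there are $M,\rho_0>0$ such that every $\Omega(t)$ is $(M,\rho_0)$-Lipschitz. Then the following hold.
\begin{enumerate}
\item $\displaystyle\sup_{t<T}\big(\|\kappa\|_{L^2(\Gamma)}+\|\nabla u\|_{L^4(\Omega)}+\|D_tu\|_{L^2(\Omega)}\big)<\infty$.
\item If $T<\infty$, then $\sup_{t<T}(\|\kappa\|_{H^2(\Gamma)}+\|u\|_{H^2(\Omega)})<\infty$. The solution continues beyond $T$ as a strong solution in the class of \cite{So92}.
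\end{enumerate}
\end{theorem}

\begin{remark}
A singularity must therefore destroy the Lipschitz character of the drop, for instance by self-contact, by a cusp or by a spiral. Some geometric hypothesis is necessary, because splashes occur. We do not decide whether cusps or spirals occur. We also do not treat a layer over a rigid bottom.
\end{remark}

\section{Discussion}

\subsection{Difficulties}
Let $r$ be the scale on which the curvature concentrates. Surface tension acts on this scale in time $r$, with velocities of order one, so we expect a blow-up limit to be a Stokes flow. There are two obstacles.

First, \eqref{energy} allows velocities of size $r^{-1/2}$ at the viscous length $r^{1/2}$. Near a reentrant corner these could overwhelm surface tension at scale $r$. Second, the limit is a large solution of a critical problem, so it cannot be treated as a perturbation of a flat surface.

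\subsection{Strategy of the proof}
We write $u=u_c+v$, where $u_c$ is the Stokes flow driven by the current shape. Rellich identities, as in \cite{DKV,FKV}, give smoothing estimates for the linear problem in the moving domain. These depend only on the Lipschitz character and the energy. We apply them by duality to the material derivative of the equation, an object whose usefulness goes back to Hoff \cite{Hoff}. The result is that the solenoidal part of $D_tu$ is $O(r^{-3/4})$ in $L^2$. This exponent is just enough to make $v$ asymptotically constant on the boundary at scale $r$.

On the boundary, $u_c=n+U$ with $U$ holomorphic. Integrals of holomorphic functions transported by $U$ are conserved; this is a form of the laws in \cite{Ri,CHK}. The boundary moves outward at unit speed relative to $U$, and we show that this drives the trajectories of $U$ far into the interior. Hence the holomorphic moments of a blow-up limit vanish, which forces it to be a half-plane. A local energy inequality for the curvature then gives a contradiction.

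\section{Notation}

We identify $\R^2$ with $\mathbb C$ and write $\partial,\db$ for the Wirtinger derivatives. The unit tangent is $\tau=in$ and $s$ is arclength, so $\partial_s\tau=-\kappa n$. We write $d$ for the distance to $\Gamma$, and $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ for the norm and inner product of $L^2(\Omega)$. We set $a=D_tu$, $e=\tau\cdot\partial_su$ and $(\nabla\phi)_{ij}=\partial_j\phi_i$. Then
\begin{equation}\label{kin}
\begin{gathered}
D_t\nabla\phi=\nabla D_t\phi-\nabla\phi\nabla u,\qquad D_t\tau=\partial_su-e\tau=(n\cdot\partial_su)n,\\
D_t\partial_s=\partial_sD_t-e\partial_s,\qquad D_t\,ds=e\,ds .
\end{gathered}
\end{equation}
The weak form of \eqref{NS} is
\begin{equation}\label{weak}
\langle a,\phi\rangle+\int_\Omega S(u,p):\nabla\phi+\int_\Gamma\tau\cdot\partial_s\phi=0\quad\text{for all smooth }\phi .
\end{equation}

For a solenoidal field $\phi$ and a scalar $\pi$ we put
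\[
W=(\nabla\phi,\pi),\qquad P=\pi-\tfrac i2\curl\phi,\qquad Q=\db\phi .
\]
Thus $|W|\asymp|P|+|Q|$. If $\dv S(\phi,\pi)=f$, direct computation gives
\begin{equation}\label{cplx}
\db P=-f/2,\quad \partial Q=-i\db\im P\quad\text{in }\Omega,\qquad \partial_s\phi=-\tau P-iSn\quad\text{on }\Gamma .
\end{equation}
For an open set $B$ define
\[
[F]_B=\|F\|_{L^2(\Gamma\cap B)}+\|F\|_{L^4(\Omega\cap B)}+\sup_{h>0}h^{-1/2}\|F\|_{L^2(\Omega\cap B\cap\{d<h\})},\qquad [F]=[F]_{\R^2}.
\]

Let $\PP$ be the orthogonal projection onto the solenoidal fields in $L^2(\Omega)$. Its kernel is $\nabla H^1_0$. A solenoidal $\phi\in H^2$ belongs to the domain $D(\A)$ of the Stokes operator if $S(\phi,\pi)n=0$ for a harmonic $\pi\in H^1$. We then set
\[
\A\phi=-\dv S(\phi,\pi),\qquad W_\phi=(\nabla\phi,\pi),\qquad \N(\phi)=\|\phi\|_{H^1}^{1/2}\big(\|\phi\|_{H^1}+\|\A\phi\|\big)^{1/2}.
\]

Fix $t_0=\min(1,T/2)$ and a small constant $\rho_1\ll\rho_0$. In Section \ref{apriori} the constants in $\lesssim$ depend only on $M,\rho_0,t_0$ and the initial energy. The \emph{curvature scale} $r(t)$ is the largest $r\le\rho_1$ such that
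\[
r\int_I\kappa^2\,ds\le1\quad\text{for every arc $I\subset\Gamma(t)$ of length }r .
\]
It is positive and continuous on $[0,T)$.

\section{A priori estimates}\label{apriori}

Throughout this section the hypotheses of Theorem \ref{main} are in force. The quoted results (A1)--(A6) are stated in the appendix.

\subsection{Stokes estimates}
We begin with estimates at a fixed time.

\begin{lemma}[Local estimates]\label{local}
Let $(\phi,\pi)\in H^2\times H^1$ satisfy $\dv\phi=0$, $\dv S=f$ and $Sn=g$. Let $z_0\in\Gamma$. The following hold with constants depending only on $M$.
\begin{enumerate}
\item If $\chi\ge0$ is Lipschitz and supported in $B_{\rho_0}(z_0)$, then
\[
\int_\Gamma\chi|W|^2\lesssim\int_\Gamma\chi|g|^2+\int_\Omega\big(\chi|f||W|+|\nabla\chi||W|^2\big).
\]
\item If $B=B_\rho(z_0)$ and $2\rho\le\rho_0$, then
\[
[W]_B\lesssim\rho^{-1/2}\|\nabla\phi\|_{L^2(\Omega\cap2B)}+\rho^{1/2}\|f\|_{L^2(\Omega\cap 2B)}+\|g\|_{L^2(\Gamma\cap2B)}.
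\]
\end{enumerate}
\end{lemma}

\begin{proof}
We use graph coordinates, in which $n_2\ge c>0$.

(1) Let $\mathcal R$ be the bulk integral on the right. Multiply the identity
\[
\tfrac12\partial_2|\D\phi|^2-\dv(S\partial_2\phi)=-f\cdot\partial_2\phi
\]
by $\chi$ and integrate. This gives $\int_\Gamma\chi|\D\phi|^2\lesssim\int_\Gamma\chi|g||W|+\mathcal R$. On $\Gamma$ we have $|\pi|\le|\D\phi|+|g|$. By \eqref{cplx} and Stokes' formula, $|\int_\Gamma\chi P^2dz|\lesssim\mathcal R$. With $\omega=\curl\phi$,
\[
\re(P^2dz)=\pm(\pi^2-\omega^2/4+\eta'\pi\omega)\,dx .
\]
Hence $\int_\Gamma\chi\omega^2\lesssim\int_\Gamma\chi\pi^2+\mathcal R$. Add these bounds and absorb.

(2) Scale so that $\rho=1$, and let $K$ be the right side. Any $k\in L^2(\Omega\cap2B)$ extends to a function of mean zero on $2B$ with comparable norm, because $|2B\setminus\Omega|\ge c$. Solve $\dv\xi=k$ in $H^1_0(2B)$ and test the equation with $\xi$. This gives $\|\pi\|_{L^2(\Omega\cap2B)}\lesssim K$. By (1), $\|W\|_{L^2(\Gamma\cap\frac32B)}\lesssim K$.

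Take a cutoff $\chi$ supported in $\frac32B$ and equal to $1$ on $B$. Put $F_1=\chi P1_\Omega$ and $F_2=\chi Q1_\Omega$. By \eqref{cplx}, both $\db F_1$ and $\partial F_2+i\db\im F_1$ have the form
\[
f_0+g_0\delta_\Gamma,\qquad \|f_0\|_{L^2}+\|g_0\|_{L^2(\Gamma)}\lesssim K .
\]
The trace maps $W^{1,4/3}(\R^2)$ and $B^{1/2}_{2,1}(\R^2)$ into $L^2(\Gamma)$. So these distributions are bounded by $CK$ in $W^{-1,4}\cap B^{-1/2}_{2,\infty}$. Ellipticity of $\partial$ and $\db$ now bounds $F_1$, and then $F_2$, in $L^4\cap B^{1/2}_{2,\infty}$. Finally, $F_i(\cdot+Che_2)$ vanishes on $\{d<h\}$. Therefore
\[
\|F_i\|_{L^2(d<h)}\le\|F_i-F_i(\cdot+Che_2)\|_{L^2}\lesssim h^{1/2}K.\qedhere
\]
\end{proof}

\begin{lemma}[Global estimate]\label{global}
If $\phi\in D(\A)$, then $[W_\phi]\lesssim\N(\phi)$.
\end{lemma}

\begin{proof}
Let $\rho=\rho_1\|\phi\|_{H^1}/(\|\phi\|_{H^1}+\|\A\phi\|)$, so that $\rho^{-1/2}\|\nabla\phi\|+\rho^{1/2}\|\A\phi\|\lesssim\N(\phi)$. Cover $\Gamma$ by balls of radius $\rho$ with bounded overlap, and sum the squares of the bounds in Lemma \ref{local}(2). This controls $W_\phi$ on $\Gamma$ and in $\{d<c\rho\}$.

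In $\{d\ge c\rho\}$, interior Stokes estimates on balls of radius comparable to $\rho$ bound $\nabla\phi$ in $L^4$. For $h\ge c\rho$ we have $h^{-1/2}\|\nabla\phi\|\lesssim\N(\phi)$. Since $\pi$ is harmonic, (A2) gives $[\pi]\lesssim\|\pi\|_{L^2(\Gamma)}$.
\end{proof}

The \emph{capillary field} $(u_c,p_c)$ is the solution of
\[
\dv S(u_c,p_c)=0,\qquad\dv u_c=0,\qquad S(u_c,p_c)n=-\kappa n
\]
that is orthogonal in $L^2(\Omega)$ to the rigid motions. Let $W_c$ and $P_c$ be the associated quantities.

\begin{lemma}[The capillary field]\label{cap}
There are a holomorphic function $U$ and a real function $A$ on $\Omega$ with
\begin{equation}\label{UA}
U'=-P_c,\quad \Delta A=2p_c\quad\text{in }\Omega,\qquad u_c=n+U,\quad A=0,\quad\nabla A=n\quad\text{on }\Gamma .
\end{equation}
Moreover $|A|\lesssim d$, $|W_c|\lesssim1/d$ and $\|u_c\|\lesssim1$. If $r\le r(t)$, then $[W_c]_{B_r(z_0)}\lesssim r^{-1/2}$ for all $z_0\in\Gamma$, and
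\begin{equation}\label{Wc}
\|W_c\|\lesssim r^{-1/2},\qquad\|W_c\|_{L^2(\Gamma)}\lesssim r^{-1},\qquad\|W_c\|_{L^4(d<r)}^2\lesssim r^{-3/2}.
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{cplx}, $P_c$ is holomorphic and $\partial_s(u_c-n)=-\tau P_c$. This gives $U$.

Let $A$ be an Airy function of the stress, so that $S_{11}=-A_{yy}$, $S_{22}=-A_{xx}$ and $S_{12}=A_{xy}$. Then $\Delta A=2p_c$ and $\partial_s\nabla A=-iSn=\partial_sn$. After adding an affine function, $A$ has the boundary values in \eqref{UA}. It is biharmonic, so $|\nabla A|\lesssim1$ by (A3). Interior estimates give
\[
|A|\lesssim d,\qquad |S|\lesssim d^{-1},\qquad |\nabla\curl u_c|=2|\nabla p_c|\lesssim d^{-2}.
\]
Subtract from $u_c$ the rigid motion that makes the velocity and the vorticity vanish at a point with $d\ge c$. Integrating from that point, we see that the resulting field has gradient $O(1/d)$ and $L^2$ norm $O(1)$. Since $u_c$ is orthogonal to the rigid motions, the subtracted motion is $O(1)$. So the same bounds hold for $u_c$.

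Let $m=\sup_{z_0}[W_c]_{B_r(z_0)}$, which is finite. Split $2B_r(z_0)$ along $\{d=\delta r\}$ to get
\[
r^{-1/2}\|W_c\|_{L^2(\Omega\cap2B_r)}\le C_\delta r^{-1/2}+C\delta^{1/2}m .
\]
Also $\|\kappa\|_{L^2(\Gamma\cap2B_r)}\lesssim r^{-1/2}$. Lemma \ref{local}(2) with $\delta$ small gives $m\lesssim r^{-1/2}$. To obtain \eqref{Wc}, sum over $O(1/r)$ boundary balls and use $|W_c|\lesssim1/d$ elsewhere.
\end{proof}

Write $a=\PP a-\nabla h$ with $h\in H^1_0$, so that $\Delta h=-\tr(\nabla u\nabla u)$. Put
\[
\tilde p=p-h,\qquad v=u-u_c,\qquad Y=1+\|\PP a\| .
\]
Then $\dv S(u,\tilde p)=\PP a$. Hence $v\in D(\A)$, with pressure $\tilde p-p_c$, and $\A v=-\PP a$.

\subsection{The acceleration}
We call a solenoidal field $\phi$ on $\Omega(t)$ a \emph{forward solution} if $\PP D_t\phi=-\A\phi$, and a \emph{backward solution} if $\PP D_t\phi=\A\phi$. Pull back by the flow of $u$, using the Piola transform. These become linear parabolic equations with smooth coefficients on a fixed space of solenoidal fields. They are uniquely solvable for $L^2$ data, and the solutions are smooth after any positive elapsed time. The inner product of a forward and a backward solution is constant. We write $E(t,t')$ for the forward evolution operator.

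\begin{lemma}[Uniform smoothing]\label{smooth}
Let $\phi$ be a forward or backward solution with datum of $L^2$ norm one. Regard $\phi$ as a function of the elapsed time $\sigma\in(0,1]$. Then
\[
\|\phi(\sigma)\|_{H^1}\lesssim\sigma^{-1/2},\qquad\int_0^\sigma\N(\phi)\lesssim\sigma^{1/4}.
\]
\end{lemma}

\begin{proof}
We treat forward solutions; the other case is symmetric. The energy identity and Korn's inequality give $\|\phi\|\le1$ and $\int_0^\sigma\|\phi\|_{H^1}^2\lesssim1$. By \eqref{kin} and $\dv D_t\phi=\tr(\nabla\phi\nabla u)$,
\[
\frac12\frac d{dt}\|\D\phi\|^2+\|\A\phi\|^2=-\int_\Omega S(\phi,\pi):(\nabla\phi\nabla u).
\]
By Lemma \ref{global} the right side is at most $C\|\nabla u\|\N(\phi)^2$. Hence
\[
\frac d{dt}\|\D\phi\|^2+\|\A\phi\|^2\lesssim(1+\|\nabla u\|^2)\|\phi\|_{H^1}^2 .
\]
By \eqref{energy}, the coefficient has bounded integral over unit time intervals. Start Gronwall's inequality at a time in $(\sigma/4,\sigma/2)$ at which $\|\phi\|_{H^1}^2\lesssim1/\sigma$. We obtain
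\[
\sup_{[\sigma/2,\sigma]}\|\phi\|_{H^1}^2+\int_{\sigma/2}^\sigma\|\A\phi\|^2\lesssim\sigma^{-1}.
\]
H\"older's inequality gives $\int_{\sigma/2}^\sigma\N(\phi)\lesssim\sigma^{1/4}$, and we sum dyadically.
\end{proof}

The next bound does not involve the curvature.

\begin{lemma}[Weak bound]\label{weakbd}
If $t\ge t_0$ and $\phi\in D(\A)$, then $|\langle a,\phi\rangle|\lesssim\N(\phi)$. Moreover,
\begin{equation}\label{vY}
\|v\|_{H^1}\lesssim Y^{1/3},\qquad[W_v]\lesssim Y^{2/3}.
\end{equation}
\end{lemma}

\begin{proof}
If $\psi$ is a backward solution, \eqref{weak} gives $\frac d{dt}\langle u,\psi\rangle=-\int_\Gamma\tau\cdot\partial_s\psi$. By Lemmas \ref{global} and \ref{smooth} and duality,
\begin{equation}\label{duh}
\|u(t')-E(t',t'-\sigma)u(t'-\sigma)\|\lesssim\sigma^{1/4},\qquad0<\sigma\le\min(1,t').
\end{equation}
Put $u_\sigma=E(t,t-\sigma)u(t-\sigma)$. For $2\sigma\le t_0$, apply \eqref{duh} at $t'=t-\sigma$ and then Lemma \ref{smooth}. This gives $\|u_\sigma-u_{2\sigma}\|_{H^1}\lesssim\sigma^{-1/4}$. Also $\|u_\sigma\|_{H^1}\lesssim1$ for $t_0/2\le\sigma\le t_0$. Summing, we find for $\sigma\le t_0$ that
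\[
\|u(t)-u_\sigma\|\lesssim\sigma^{1/4},\qquad\|u_\sigma\|_{H^1}\lesssim\sigma^{-1/4}.
\]
Therefore
\[
|\langle\D u,\D\phi\rangle|\le|\langle u-u_\sigma,\A\phi\rangle|+|\langle\D u_\sigma,\D\phi\rangle|\lesssim\sigma^{1/4}\|\A\phi\|+\sigma^{-1/4}\|\phi\|_{H^1}.
\]
Optimizing in $\sigma$ bounds this by $C\N(\phi)$. The first claim now follows from \eqref{weak} and Lemma \ref{global}.

Taking $\phi=v$ gives $\|\D v\|^2\lesssim\N(v)$. Since $\|v\|\lesssim1$ and $\|\A v\|\le Y$, we get $\|v\|_{H^1}\lesssim Y^{1/3}$ and $\N(v)\lesssim Y^{2/3}$.
\end{proof}

\begin{prop}[Acceleration estimate]\label{acc}
Let $Y_*$ be the supremum of $Y$ on $[t_0,3t_0/2]$. There is $r_1>0$ such that, if $r\le r_1$ and $r(t)\ge r$ on $[0,t_*]$, then
\[
\sup_{[t_0,t_*]}Y\lesssim r^{-3/4}+Y_* .
\]
\end{prop}

\begin{proof}
Let $\psi$ be a backward solution with harmonic pressure $\pi$. By \eqref{weak},
\[
\langle a,\psi\rangle=-\langle\D u,\D\psi\rangle-\int_\Gamma\tau\cdot\partial_s\psi .
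\]
We differentiate this using \eqref{kin}. The terms containing $a$ and $\dot\psi=D_t\psi$ are evaluated by testing the equation of $\psi$ with $a$, and that of $u$ with $\dot\psi$:
\begin{align*}
\langle\D a,\D\psi\rangle&=\langle\PP a,\A\psi\rangle+\int_\Omega\pi\tr(\nabla u\nabla u),\\
\langle\D u,\D\dot\psi\rangle+\int_\Gamma\tau\cdot\partial_s\dot\psi&=-\langle\PP a,\A\psi\rangle+\int_\Omega\tilde p\tr(\nabla\psi\nabla u).
\end{align*}
The leading terms cancel, and we are left with
\[
\frac d{dt}\langle a,\psi\rangle=\int_\Omega S(u,\tilde p):(\nabla\psi\nabla u)+\int_\Omega S(\psi,\pi):(\nabla u\nabla u)-\int_\Gamma(n\cdot\partial_su)(n\cdot\partial_s\psi).
\]
The bulk integrands are bounded by $C(|W_c|^2+|W_c||W_v|+|W_v||\nabla v|)|W_\psi|$.

For the first product, use \eqref{Wc} on $\{d<r\}$ and $|W_c|\lesssim1/d$ on dyadic strips. This gives
\[
\int_\Omega|W_c|^2|W_\psi|\lesssim\Big(r^{-3/2}r^{1/2}+\sum_{h=2^ir}h^{-2}h^{1/2}h^{1/2}\Big)[W_\psi]\lesssim r^{-1}\N(\psi).
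\]
For the other two use H\"older's inequality with exponents $2,4,4$, and for the boundary term use Cauchy--Schwarz. By \eqref{Wc} and \eqref{vY},
\[
\Big|\frac d{dt}\langle a,\psi\rangle\Big|\lesssim\big(r^{-1}+r^{-1/2}Y^{2/3}+Y\big)\N(\psi).
\]

Let $r_1\le t_0/2$ and $3t_0/2\le t\le t_*$. Give $\psi$ a datum of norm one at time $t$. Integrate from $t'$ to $t$, and average over $t'\in[t-r,t]$. By Lemmas \ref{smooth} and \ref{weakbd}, the average of $|\langle a,\psi\rangle(t')|$ is $O(r^{-3/4})$. With $\bar Y=\sup_{[t_0,t_*]}Y$, we conclude that
\[
Y(t)\lesssim r^{-3/4}+r^{-1/4}\bar Y^{2/3}+r^{1/4}\bar Y .
\]
Young's inequality and the smallness of $r_1$ finish the proof.
\end{proof}

\subsection{Blow-up limits}
From here to the end of Section \ref{apriori} we suppose, for a contradiction, that $\inf r(t)=0$. Choose $t_j\to T$ with
\[
r_j=r(t_j)=\min_{[0,t_j]}r\to0 .
\]
At time $t_j$ some arc of length $r_j$ has $\int\kappa^2=1/r_j$. Let $z_j(t)$ be the path of a fluid particle that lies on this arc at time $t_j$.

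We pass to the variables $(z-z_j(t))/r_j$ and $(t-t_j)/r_j$. We subtract $z_j'$ from $u$, multiply stresses by $r_j$, and divide $A$ by $r_j$. We keep the same letters and suppress $j$. On every bounded interval of times $t\le0$, the following hold uniformly for large $j$, by Lemma \ref{cap}, Proposition \ref{acc} and \eqref{vY}.
\begin{itemize}
\item The domain is $(M,\rho_0/r_j)$-Lipschitz, and $\int\kappa^2\le1$ on unit arcs. The boundary moves with velocity $u$. We have $0\in\Gamma$ and $u(0)=0$.
\item $\dv S(u,\tilde p)=f$ and $S(u,\tilde p)n=-\kappa n$. Here $f$ is the rescaled field $r_j^2\PP a$, so $\|f\|\lesssim r_j^{1/4}$.
\item $[W_v]\lesssim1$, $[W_c]_{B_1(z)}\lesssim1$ for $z\in\Gamma$, $|W_c|\lesssim1/d$ and $|A|\lesssim d$.
\end{itemize}
Add a constant to $U$ so that $U(0)=-n(0)$. Then
\begin{equation}\label{V}
V=1+U\cdot n+\varepsilon\quad\text{on }\Gamma,\qquad\varepsilon=(v-v(0))\cdot n .
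\end{equation}

\begin{lemma}[Inertia is negligible]\label{negl}
We have $|\varepsilon|\lesssim|z|^{1/2}$ on $\Gamma$. As $j\to\infty$, $\varepsilon\to0$ uniformly on bounded sets of space and time. Moreover $|U(z)-U(z')|\lesssim|z-z'|^{1/2}$ for $|z-z'|\le1$, and $|U(z)|\lesssim\log(2+|z|)$ for $|z|\le\rho_1/r_j$.
\end{lemma}

\begin{proof}
The first bound follows from $\|\partial_sv\|_{L^2(\Gamma)}\lesssim1$, since arcs are comparable to chords. Apply Lemma \ref{local}(1) to $v$, with a cutoff between $B_\rho$ and $B_{2\rho}$. Since $\|W_v\|_{L^4}\lesssim1$,
\[
\int_{\Gamma\cap B_\rho}|W_v|^2\lesssim\rho^{1/2}\|f\|+\|W_v\|^2_{L^4(\Omega\cap B_{2\rho}\setminus B_\rho)} .
\]
Fix $R'$. Among the radii $\rho=2^iR'$, $1\le i\le J$, there is one for which the last term is $O(J^{-1/2})$. Let $j\to\infty$ and then $J\to\infty$. This shows that $\|\partial_sv\|_{L^2(\Gamma\cap B_{R'})}\to0$, which gives the second claim.

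The H\"older bound for $U$ follows from the $L^4$ bound for $U'$ on unit balls. Integrating $|U'|\lesssim1/d$ then gives the logarithmic bound.
\end{proof}

Let $\Phi_{t,t'}$ be the flow of $\dot z=U(t,z)$ from time $t'$ to time $t$. It is holomorphic and injective where it is defined. Let $K$ be a large constant depending only on $M$.

\begin{lemma}[Trajectories recede]\label{recede}
Let $L$ be large, let $R=L\log^2L$, and let $j$ be large depending on $L$. For $-L\le t'\le t\le0$, the map $\Phi_{t,t'}$ sends $\overline{\Omega(t')}\cap B_{KR}$ into $\overline{\Omega(t)}$ and moves points by at most $R/10$. If $z\in\Omega(-L)\cap B_{2R}$, then $\Phi_{0,-L}(z)$ has distance at least $L^{1/2}$ from $\Gamma(0)$.
\end{lemma}

\begin{proof}
Let $R'\ge 3KR$ be a radius to be fixed in terms of $L$. Take $j$ so large that $|\varepsilon|\le1/2$ on $\Gamma\cap B_{R'}$. In $B_{2KR}$ a trajectory $z(t)$ has speed $O(\log R)$, which gives the bound on the displacement. Let $d(t)$ be its distance to $\Gamma(t)$, and let $x$ be a nearest boundary point. By \eqref{V}, for almost every $t$,
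\[
d'=1+\varepsilon(x)+(U(x)-U(z))\cdot n(x).
\]
By Lemma \ref{negl} there is $c_0\in(0,1/4]$ such that $d'\ge1/4$ whenever $d\le c_0$. So the trajectory stays in the fluid. Now let it start in $B_{2R}$ at time $-L$. Then $c_0\le d(t)\le3R$ for $t\ge1-L$.

\emph{Step 1: the conformal radius.} Let $\Psi$ map the unit disc conformally onto $\Omega(t)$, with $\Psi(0)=z(t)$ and $\varrho=\Psi'(0)>0$. Then $d\le\varrho\le4d$. The function $(\partial_t\Psi-U\circ\Psi)/(\zeta\Psi')$ is holomorphic. By \eqref{V}, its real part on the unit circle is $(1+\varepsilon)/|\Psi'|$. Evaluating at $\zeta=0$ gives
\[
(\log\varrho)'=\re U'(z(t))+\frac1{2\pi}\int_0^{2\pi}\frac{1+\varepsilon}{|\Psi'|}\,d\theta .
\]
By Jensen's inequality, the mean of $1/|\Psi'|$ is at least $1/\varrho$.

The contribution of $\varepsilon$ from $\Gamma\setminus B_{R'}$ is $2\pi\int_{\Gamma\setminus B_{R'}}\varepsilon k^2ds$, where $k$ is the density of harmonic measure at $z(t)$. Consider the region $|x|\asymp\rho\ge R'$. By (A4), both its harmonic measure and the Green function on it are $O((R/\rho)^{1/2})$. Since $\Gamma$ is uniformly $C^{1,1/2}$ at unit scale, the boundary gradient estimate gives $k\lesssim(R/\rho)^{1/2}$ there. The contribution is thus bounded by a multiple of
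\[
\sum_{\rho=2^iR'}\rho^{1/2}\,\frac R\rho\lesssim RR'^{-1/2}.
\]
Fix $R'$ so large that the contribution is at most $1/L$. Then
\begin{equation}\label{crad}
(\log\varrho)'\ge\re U'(z(t))+\frac1{2\varrho}-\frac1L .
\end{equation}

\emph{Step 2: the total compression.} We have $\int_{t'}^0\re U'(z(t))\,dt=\log|\Phi_{0,t'}'(z(t'))|$. Move down from $z(t')$ in the graph coordinates to a point $b$ with $d(b)\ge R$ and $B_R(b)\subset B_{KR}$. The displacement bound and Cauchy's estimate give $|\Phi'_{0,t'}(b)|\ge1/2$.

The points $z(t')$ and $b$ are joined in $B_{KR}$ by a chain of $O(\log(6R/d(t')))$ Whitney discs. Koebe's distortion theorem gives
\[
|\Phi'_{0,t'}(z(t'))|\ge c\,(d(t')/R)^m,\qquad m=m(M).
\]
Integrating \eqref{crad}, we obtain
\begin{equation}\label{crad2}
\log\frac{\varrho(0)}{\varrho(t')}\ge\int_{t'}^0\frac{dt}{2\varrho}+m\log\frac{d(t')}R-C .
\end{equation}

\emph{Step 3: conclusion.} With $t'=1-L$, \eqref{crad2} gives $\int_{1-L}^0dt/\varrho\lesssim\log R$. So there is a time $t'$ at which $d(t')\gtrsim L/\log R\gtrsim R/\log^3L$. Apply \eqref{crad2} again from that time. We get $d(0)\gtrsim R(\log L)^{-3-3m}$, which exceeds $L^{1/2}$ when $L$ is large.
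\end{proof}

\begin{prop}[Limits are flat]\label{flat}
For each $t\in[-1,0]$, every subsequential limit of the rescaled domains at time $t$ is a half-plane.
\end{prop}

\begin{proof}
The estimates above are invariant under a bounded shift of time, so we may take $t=0$. A limit $\Omega_\infty$ is the region below a Lipschitz graph, in suitable coordinates.

For any smooth function $\varphi$, \eqref{V} gives
\[
\frac d{dt}\int_\Omega\varphi=\int_\Omega\big(\partial_t\varphi+U\cdot\nabla\varphi+\varphi\dv U\big)+\int_\Gamma(1+\varepsilon)\varphi .
\]
By \eqref{UA}, $\dv U=-\Delta A$ and $\int_\Gamma\varphi=\int_\Omega(\varphi\Delta A-A\Delta\varphi)$. Hence
\begin{equation}\label{moment}
\frac d{dt}\int_\Omega\varphi=\int_\Omega\big(\partial_t\varphi+U\cdot\nabla\varphi-A\Delta\varphi\big)+\int_\Gamma\varepsilon\varphi .
\end{equation}

Fix $z_0\notin\overline{\Omega_\infty}$, and take $L,R,j$ as in Lemma \ref{recede} with $R\gg|z_0|$. Let $\chi_R$ be a standard cutoff between $B_R$ and $B_{2R}$. Apply \eqref{moment} to
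\[
\varphi=\chi_RH,\qquad H(t,z)=(\Phi_{0,t}(z)-z_0)^{-6}.
\]
The function $H$ is holomorphic, is bounded in terms of $z_0$, and satisfies $\partial_tH+U\cdot\nabla H=0$. So the bulk integrand in \eqref{moment} is supported in $R\le|z|\le2R$. There $|H|+d|H'|\lesssim R^{-6}$, by the displacement bound and Cauchy's estimate.

Since $|A|\lesssim d$, the bulk integral is $O(R^{-5}\log R)$. The boundary integral tends to zero as $j\to\infty$. At time $-L$, Lemma \ref{recede} gives $|H|\le L^{-3}$ on $B_{2R}$. Integrate over $[-L,0]$ and let $j\to\infty$:
\[
\Big|\int_{\Omega_\infty}\chi_R\,(z-z_0)^{-6}\Big|\lesssim R^2L^{-3}+LR^{-5}\log R .
\]
Letting $L\to\infty$ shows that $\int_{\Omega_\infty}(z-z_0)^{-6}=0$. Lemma \ref{half} applies.
\end{proof}

\subsection{The curvature}
We stay in the rescaled variables. Fix $\chi\in C_c^\infty(B_2)$ with $\chi=1$ on $B_1$.

\begin{lemma}[Local energy inequality]\label{curv}
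For $t\in[-1,0]$,
\[
\frac d{dt}\int_\Gamma\chi^2\kappa^2+c\,\|\chi\partial_s\tau\|_{H^{1/2}(\Gamma)}^2\le C .
\]
\end{lemma}

\begin{proof}
We work in the part of $\Omega$ inside a coordinate rectangle of bounded size that contains $B_2$. There $u$ is bounded, $(\nabla u,\tilde p)$ is bounded in $L^4$ and in $L^2(\Gamma)$, and $f$ is bounded in $L^2$. Since $\tau$ is bounded in $H^1(\Gamma)$, it extends to a field $X$ that is bounded in $W^{1,4}$. Put $Z=X\cdot\nabla$ and $\xi=Z(\chi u)$. Then $\xi$ and $\dv\xi$ are bounded in $L^2$.

Test the Stokes equation with $\chi Z\psi$ and integrate by parts along $X$. No boundary term arises, since $X\cdot n=0$. Every commutator is a product of two bounded $L^4$ functions, paired with $\nabla\psi$. Thus
\begin{equation}\label{tang}
\int_\Omega\big(\D\xi-Z(\chi\tilde p)I\big):\nabla\psi+\int_\Gamma\chi\partial_s\tau\cdot\partial_s\psi=O(\|\nabla\psi\|).
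\end{equation}
The mean of $Z(\chi\tilde p)$ is bounded. So test functions in $H^1_0$ give $\|Z(\chi\tilde p)\|\lesssim1+\|\nabla\xi\|$. General test functions then give
\begin{equation}\label{tang2}
\|\chi\partial_s\tau\|_{H^{1/2}}\lesssim1+\|\nabla\xi\| .
\end{equation}

Now take $\psi=\xi$. On $\Gamma$, the function $\partial_s\xi-\chi\partial_s^2u$ is bounded in $L^2$. By \eqref{kin},
\[
\partial_s\tau\cdot\partial_s^2u=\tfrac12D_t\kappa^2+2e\kappa^2 .
\]
As $D_t\chi$ is bounded, we obtain
\[
\frac12\frac d{dt}\int_\Gamma\chi^2\kappa^2+\|\D\xi\|^2\lesssim1+\|\nabla\xi\|+\int_\Gamma\chi^2|e|\kappa^2 .
\]
The last term is at most $C\|\chi\kappa\|_{L^4}^2\lesssim\|\chi\partial_s\tau\|_{H^{1/2}}$. Korn's inequality and \eqref{tang2} finish the proof.
\end{proof}

\subsection{Synthesis}

\begin{proof}[Proof of Theorem \ref{main}(1)]
Put $g_j=\chi\partial_s\tau$, viewed as a function of arclength from the origin. It is bounded in $L^2$ at each time. By Proposition \ref{flat}, the tangent becomes constant on the support of $\chi$ for each $t\in[-1,0]$. Hence $g_j(t)\to0$ in $H^{-1/2}$.

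By Lemma \ref{curv}, $g_j$ is bounded in $L^2(-1,0;H^{1/2})$. Interpolation and dominated convergence give
\[
\int_{-1}^0\|g_j\|_{L^2}^2\,dt\to0 .
\]
On the other hand, $\|g_j(0)\|_{L^2}^2\ge1$ by the choice of $z_j$. Lemma \ref{curv} then gives $\|g_j(t)\|_{L^2}^2\ge1/2$ on an interval $[-c,0]$ independent of $j$. This is a contradiction.

Therefore $\inf r(t)>0$, and $\kappa$ is bounded in $L^2$. Proposition \ref{acc} bounds $\PP a$. Lemma \ref{cap} and \eqref{vY} bound $[W_c]$ and $[W_v]$. Finally, $\|\nabla h\|\lesssim\|\nabla u\|_{L^4}^2$, so $a$ is bounded in $L^2$.
\end{proof}

\section{Higher regularity and continuation}

In this section $T<\infty$, we use the original variables, and $W=(\nabla u,p)$. Constants may now depend on $T$ and on the bounds just proved, which give
\begin{equation}\label{base}
\|\tau\|_{H^1(\Gamma)}+\|a\|+\|W\|_{L^4(\Omega)}+\|W\|_{L^2(\Gamma)}\lesssim1 .
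\end{equation}
These bounds are subcritical, and the rest of the proof is an energy argument.

\begin{lemma}[Tangential estimates]\label{high}
Let $k\in\{1,2,3\}$. If $k=3$, assume that $\tau$ is bounded in $H^2$. Put $\Lambda=1+\|W\|_{H^k(\Omega)}+\|\tau\|_{H^{k+1/2}(\Gamma)}$. Then
\[
\frac d{dt}\|\partial_s^k\tau\|_{L^2(\Gamma)}^2+c\Lambda^2\lesssim1+\|a\|_{H^{k-1}}^2 .
\]
\end{lemma}

\begin{proof}
In each graph chart, flatten $\Gamma$ by the Poisson extension of the graph function, and take the unit tangent field of the flattened horizontal lines. A partition of unity then gives a bounded extension $X$ of $\tau$. It satisfies $|X|\ge1/2$ in a fixed neighborhood of $\Gamma$, and
\[
\|\nabla X\|_{H^m}\lesssim\|\tau\|_{H^{m+1/2}},\qquad 1/2\le m\le3 .
\]
So $\nabla X$ and $W$ are both $O(1)$ in $L^4$ and $O(\Lambda)$ in $H^k$. Put $Z=X\cdot\nabla$ and $\xi=Z^ku$.

The bulk commutators below that do not contain $a$ are products of $l\ge2$ factors from $\{\nabla X,W\}$, carrying at most $k+1-l$ derivatives in total. Estimate each factor in $L^{2l}$ by the Gagliardo--Nirenberg inequality. The product is then $O(\Lambda^{(k-l/2)/(k-1/2)})$ in $L^2$. The terms containing $a$ are $O(\|a\|_{H^{k-1}})$; for $k=3$ this uses the extra hypothesis. All of these terms are thus $O(\Theta)$, where
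\[
\Theta=\Lambda^\theta+\|a\|_{H^{k-1}}\quad\text{for some }\theta<1 .
\]
Testing \eqref{weak} with $Z^k\psi$ and integrating by parts along $X$, we get
\[
\int_\Omega(\D\xi-Z^kp\,I):\nabla\psi+\int_\Gamma\partial_s^k\tau\cdot\partial_s\psi=O(\Theta\|\nabla\psi\|),\qquad\|\xi\|+\|\dv\xi\|\lesssim\Theta .
\]
As in Lemma \ref{curv}, it follows that $\|Z^kp\|+\|\tau\|_{H^{k+1/2}}\lesssim\|\nabla\xi\|+\Theta$.

Where $|X|\ge1/2$, the system \eqref{cplx} expresses $\nabla W$ linearly in terms of $ZW$ and $a$. Iterate this, and use interior estimates away from $\Gamma$. With Korn's inequality we obtain $\Lambda\lesssim\|\D\xi\|+\Theta$.

Now take $\psi=\xi$ and use $\partial_su=D_t\tau+e\tau$. The boundary term equals $\frac12\frac d{dt}\|\partial_s^k\tau\|_{L^2}^2$ plus remainders. One remainder is $\int(\tau\cdot\partial_s^k\tau)\partial_s^ke$. Since $|\tau|=1$, the factor $\tau\cdot\partial_s^k\tau$ contains only lower derivatives, and we integrate by parts once.

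After this, every remainder is the integral of a product of $l\ge3$ factors from $\{e,\partial_s\tau\}$. These carry $2k+1-l$ derivatives in total, and at most $k-1$ each. Both $e$ and $\partial_s\tau$ are $O(1)$ in $L^2$ and $O(\Lambda)$ in $H^{k-1/2}$. Estimating each factor in $L^l$ bounds the remainder by $C\Lambda^{(2k-l/2)/(k-1/2)}$, and this exponent is less than $2$. Young's inequality completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(2)]
A dot denotes $D_t$, and $L^q_t$ means $L^q(0,T)$. Put $\vartheta=n\cdot\partial_su$. Differentiating \eqref{weak} along the flow gives
\begin{equation}\label{dweak}
\langle\dot a,\phi\rangle+\int_\Omega(\D a-\dot pI):\nabla\phi+\int_\Gamma\vartheta\,n\cdot\partial_s\phi=\int_\Omega G:\nabla\phi,\qquad\dv a=\tr(\nabla u\nabla u).
\end{equation}
Here $G$ is a quadratic expression in $W$ with constant coefficients.

\emph{Step 1.} By Lemma \ref{high} with $k=1$, we have $W\in L^2_tH^1$. Take $\phi=a$ in \eqref{dweak}. Use $n\cdot\partial_sa=\dot\vartheta+O(|\nabla u|^2)$, and move the time derivative off $\dot p$. This gives
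\[
\frac d{dt}\Big(\frac12\|a\|^2+\frac12\int_\Gamma\vartheta^2-\int_\Omega p\tr(\nabla u\nabla u)\Big)+\|\D a\|^2\lesssim\|W\|_{L^4}^2\|\nabla a\|+\|W\|_{L^4}^4+\int_\Gamma|\nabla u|^3 .
\]
By \eqref{base}, the quantity in parentheses is bounded and the last term is $O(\|W\|_{H^1})$. Hence $a\in L^2_tH^1$.

\emph{Step 2.} By Lemma \ref{high} with $k=2$, we have $\tau\in L^\infty_tH^2$ and $\beta:=1+\|W\|_{H^2}\in L^2_t$. In particular $\Gamma$ is uniformly $C^{1,1}$. Applying (A5) to \eqref{weak} gives $W\in L^\infty_tH^1$. Applying it to \eqref{dweak} gives
\[
\|a\|_{H^2}+\|\dot p\|_{H^1}\lesssim\|\dot a\|+\|G\|_{H^1}+\|\vartheta n\|_{H^{3/2}(\Gamma)}+\|a\|\lesssim\|\dot a\|+\beta .
\]

\emph{Step 3.} Take $\phi=\dot a$ in \eqref{dweak}, and set
\[
\mathcal E=\tfrac12\|\D a\|^2-\int_\Omega G:\nabla a+\int_\Gamma\vartheta\,n\cdot\partial_sa .
\]
The last two terms are $O(\|a\|_{H^1})$, so $\mathcal E+C\asymp1+\|\nabla a\|^2$. We have $|\dv\dot a|\lesssim|\nabla a||W|+|W|^3$ and $|\dot G|\lesssim(|\nabla a|+|\dot p|)|W|+|W|^3$. Hence
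\begin{align*}
\mathcal E'+\|\dot a\|^2&\lesssim\int_\Omega\big(|\dot p|+|\nabla a|+|W|^2\big)\big(|\nabla a||W|+|W|^3\big)+\int_\Gamma\big(|\nabla a|^2+|W|^4\big)\\
&\lesssim(\|\dot p\|+\|\nabla a\|+1)(\beta\|\nabla a\|+1)+\|\nabla a\|\|a\|_{H^2}+1 .
\end{align*}
By Step 2 and Young's inequality, $\mathcal E'+\frac12\|\dot a\|^2\lesssim\beta^2(1+\|\nabla a\|^2)$. Gronwall's inequality gives $\dot a\in L^2_tL^2$, and so $a\in L^2_tH^2$.

\emph{Step 4.} By Lemma \ref{high} with $k=3$, we have $\tau\in L^\infty_tH^3$. Together with Step 2, this proves the stated bounds.

Since $\nabla u\in L^2_tL^\infty$ and $a\in L^\infty_tL^2$, the flow map and the Lagrangian velocity converge as $t\to T$. The limit domain is Lipschitz with boundary of class $H^4$. The limit velocity lies in $H^2$, is solenoidal, and has zero tangential stress. We restart the solution from this state by (A6).
\end{proof}

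\appendix
\section{Generic tools}

We use the following known results. In (A1)--(A3) the constants depend only on $M$, $\rho_0$ and the diameter of the simply connected domain $\Omega\subset\R^2$.

\begin{enumerate}
\item[(A1)] The Korn, Poincar\'e, trace and Gagliardo--Nirenberg inequalities hold. The equation $\dv\xi=k$ has a solution in $H^1_0$ with $\|\xi\|_{H^1}\lesssim\|k\|$ for every $k\in L^2$ of mean zero.
\item[(A2)] (Dahlberg \cite{Da}.) The nontangential maximal function of a harmonic function $\pi\in H^1(\Omega)$ has $L^2(\Gamma)$ norm at most $C\|\pi\|_{L^2(\Gamma)}$. Consequently $[\pi]\lesssim\|\pi\|_{L^2(\Gamma)}$.
\item[(A3)] (Pipher--Verchota \cite{PV}.) If $A$ is biharmonic and smooth up to the boundary, then $\|\nabla A\|_{L^\infty(\Omega)}\lesssim\|\nabla A\|_{L^\infty(\Gamma)}$.
\item[(A4)] (Beurling; see \cite{GM}.) Let $\Omega$ be simply connected, $0\in\Gamma$ and $\rho\ge4|z|$. The harmonic measure at $z$ of $\Gamma\setminus B_\rho$ is at most $C(|z|/\rho)^{1/2}$, with $C$ absolute. The Green function with pole $z$ obeys the same bound on $\Omega\setminus B_\rho$.
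\item[(A5)] In a bounded $C^{1,1}$ domain, with a constant depending on its $C^{1,1}$ character,
\[
\|\phi\|_{H^2}+\|\pi\|_{H^1}\lesssim\|\dv S(\phi,\pi)\|+\|\dv\phi\|_{H^1}+\|S(\phi,\pi)n\|_{H^{1/2}(\Gamma)}+\|\phi\| .
\]
\item[(A6)] (Solonnikov \cite{So92}.) Let $\ell\in(1/2,1)$. Let the initial domain be bounded with boundary of class $H^{\ell+5/2}$. Let $u_0\in H^{\ell+1}$ be solenoidal with zero tangential stress. Then \eqref{NS} has a unique local solution whose Lagrangian velocity lies in $L^2_tH^{\ell+2}\cap H_t^{\ell/2+1}L^2$.
\end{enumerate}

The last lemma is a special case of Sakai's classification of null quadrature domains \cite{Sa}. We include the short proof.

\begin{lemma}\label{half}
Let $\Omega$ be the region below the graph of a Lipschitz function on $\R$. If $\int_\Omega(z-w)^{-6}\,dx\,dy=0$ for all $w\notin\overline\Omega$, then $\Omega$ is a half-plane.
\end{lemma}

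\begin{proof}
Fix $b\notin\overline\Omega$ and put
\[
C(w)=\int_\Omega\frac{(w-b)^5}{(z-w)(z-b)^5}\,dx\,dy .
\]
This function is continuous, has polynomial growth, and satisfies $\db C=-\pi1_\Omega$. Outside $\overline\Omega$ its fifth derivative vanishes, and it has a zero of order five at $b$. So $C=0$ outside $\Omega$. Thus $F(w)=\bar w+C(w)/\pi$ is holomorphic in $\Omega$ and equals $\bar w$ on $\partial\Omega$.

Let $\Psi$ map the upper half-plane conformally onto $\Omega$, fixing $\infty$. It has polynomial growth, because $\Omega$ is a quasidisc. The formula $\Psi(\zeta)=\overline{F(\Psi(\bar\zeta))}$ extends $\Psi$ to an entire function of polynomial growth, that is, to a polynomial.

A polynomial that is injective on a half-plane has degree at most two. In degree two the image omits no open sector, whereas $\Omega$ omits one. Hence $\Psi$ is affine.
\end{proof}

\end{document}
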